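# Ultrarelativistic kink collisions for the $\phi^6$ model and other scalar field models

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine, for all time, which vacuum is left between two kinks that collide at a speed close to that of light. The result covers scalar field models in dimension $1+1$ with finitely many vacua and any number of components, under one inequality for a solution of an ordinary differential equation. The collision need not be close to an elastic one. For the $\phi^6$ model, exactly two kinks leave a fast kink-kink collision, with at least $91.4\%$ of the incoming Lorentz factor, and a fast kink-antikink pair over the central vacuum escapes as its mirror image. For suitable polynomial potentials, two incoming kinks produce arbitrarily many outgoing ones. The main tool is an almost monotonicity formula whose error does not depend on the total energy.

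## 1. Introduction

We study the equation
$$\partial_t^2\phi-\partial_x^2\phi+\nabla U(\phi)=0,\qquad \phi:\mathbb R\times\mathbb R\to\mathbb R^n. \tag{1.1}$$
The potential $U\ge0$ is smooth and $\liminf_{|z|\to\infty}U(z)>0$. Its zeros, the *vacua*, form a finite set $\mathcal V$ with at least two points, and the Hessian of $U$ is positive definite on $\mathcal V$. The $\phi^6$ model is the case $n=1$, $U(\phi)=\phi^2(1-\phi^2)^2$. The energy and the momentum are
$$E=\int_{\mathbb R}e\,dx,\quad e=\frac{|\phi_t|^2+|\phi_x|^2}{2}+U(\phi),\qquad P=-\int_{\mathbb R}\phi_t\cdot\phi_x\,dx .$$
Finite energy solutions are global and bounded. They conserve $E$ and $P$, and tend to fixed vacua as $x\to\pm\infty$.

A *kink* is a nonconstant solution of $H''=\nabla U(H)$ with limits in $\mathcal V$. Its *mass* is $\int|H'|^2=\int2U(H)$. Fix a kink $H_1$ from $\omega_-$ to $\omega_0$ and a kink $H_2$ from $\omega_0$ to $\omega_+$, with masses $M_1$ and $M_2$. For a speed $v=\tanh\theta$, set
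$$K=H_1(\xi_1)+H_2(\xi_2)-\omega_0,\qquad \xi_1=x\cosh\theta-t\sinh\theta,\quad \xi_2=x\cosh\theta+t\sinh\theta .$$
For $n=1$, Chen and Jendrej [5] proved that exactly one solution $\phi_\theta$ approaches $K$ exponentially in $H^1\times L^2$ as $t\to-\infty$. Lemma 4.1 below constructs $\phi_\theta$ for every $n$ when $\theta$ is large. The collision problem, recorded as open in [5], is to describe $\phi_\theta$ as $t\to+\infty$.

Moutinho [14, 15] treated two $\phi^6$ kinks with $v\ll1$. He built approximate solutions of every order and deduced that the kinks come out with a defect smaller than any power of $v$. Near-elasticity also underlies the work of Martel and Merle [13] on the quartic gKdV equation and that of Abou Salem, Fröhlich and Sigal [1] on fast Schrödinger solitons. For kinks at large mutual distance see [9, 10], and for the asymptotic stability of one kink see [6, 12].

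At high speed the expected picture comes from physics. By the *free passage* rule of Giblin, Hui, Lim and Yang [8], the field between the kinks takes the value $\omega_-+\omega_+-\omega_0$ just after they cross. Jinno, Konstandin and Takimoto [11] proposed, and tested numerically, that it then follows the *trapping equation*
$$\Phi''+\frac{\Phi'}{\tau}+\nabla U(\Phi)=0,\qquad \Phi(0)=\Phi_0:=\omega_-+\omega_+-\omega_0,\quad\Phi'(0)=0, \tag{1.2}$$
where $\tau=\sqrt{t^2-x^2}$. A formal expansion for periodic potentials is given in [2]. Simulations show escape above a critical speed [4], a change of topological sector in the $\phi^6$ model [7], and the creation of new kinks in the $\phi^8$ model [3].

Our aim is to prove statements of this kind up to $t=+\infty$. The difficulty is that the outgoing fronts are in general not small perturbations of kinks, and the energy of the defect is unbounded as $v\to1$. One has to show that this energy never brings the kinks back.

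### 1.1 Main results

**Definition.** For $z,z'\in\mathbb R^n$, let $d(z,z')$ be the infimum of $\int\sqrt{2U(\gamma)}\,|\gamma'|$ over the paths $\gamma$ from $z$ to $z'$. For $\omega\in\mathcal V$, let $M(\omega)$ be the $d$-distance from $\omega$ to the nearest other vacuum.

If $n=1$, then $M(\omega)$ is the least mass of a kink ending at $\omega$. The first statement gives a meaning to the outcome of a collision.

**Proposition 1.1.** *Let $\phi$ be any finite energy solution, with limits $\omega_\pm$ as $x\to\pm\infty$. There are a nonnegative measure $\mu$ on $\mathbb R$ with*
$$\int e^{\pm\eta}\,d\mu(\eta)\le E\pm P, \tag{1.3}$$
*and a step function $\Omega:\mathbb R\to\mathcal V$ with finitely many jumps, equal to $\omega_\pm$ near $\pm\infty$, such that*
$$\lim_{t\to+\infty}\phi(t,t\tanh\eta)=\Omega(\eta),\qquad \lim_{t\to+\infty}\int_{t\tanh\eta}^{t\tanh\eta'}e\,dx=\int_\eta^{\eta'}\cosh k\,d\mu(k)$$
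*whenever $\eta<\eta'$ are not atoms of $\mu$. Moreover $d(\Omega(k-),\Omega(k+))\le\mu(\{k\})$ for all $k$.*

We call a jump $k$ of $\Omega$ an outgoing *wall*. It has velocity $\tanh k$, Lorentz factor $\cosh k$ and mass $\mu(\{k\})$.

For the solution of (1.2), put
$$\mathcal E(\tau)=\tfrac12|\Phi'(\tau)|^2+U(\Phi(\tau)),\qquad \sigma=\limsup_{\tau\to\infty}\tau\,\mathcal E(\tau).$$
If $\sigma<\infty$, then $\Phi$ converges to a vacuum, which we denote by $\omega_*$. A property is said to hold *near $\phi_\theta$* if it holds for all solutions whose data at $t=0$ lie in some $H^1\times L^2$ neighbourhood of those of $\phi_\theta$. The neighbourhood may depend on $\theta$.

**Theorem 1.2.** *Assume that $\sigma<M(\omega_*)$, and let $\sigma<c'<M(\omega_*)$. There are $R,T>0$ such that, for all $\theta\ge R$, the following holds near $\phi_\theta$.*

1. *If $t^2-x^2\ge T^2$, $t>0$ and $|x|\le t\tanh(\theta-R)$, then $d(\phi(t,x),\omega_*)\le c'$.*
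2. *$\Omega(\eta)=\omega_*$ for $|\eta|<\theta-R$, and $\Omega(\eta)=\omega_\pm$ for $\pm\eta>\theta+R$.*

*Assume in addition that $\Phi_0\in\mathcal V$, so that $\sigma=0$. Put $M_1'=\int2U(H_1+\omega_+-\omega_0)$ and let $\varepsilon>0$.*

3. *For $\theta$ large and near $\phi_\theta$, the walls $k_j>0$ and their masses $m_j$ satisfy*
$$\sum_jm_je^{k_j-\theta}\le M_1+\varepsilon,\qquad\sum_jm_je^{\theta-k_j}\le M_1'+\varepsilon. \tag{1.4}$$
*The mirror statement holds for the walls $k_j<0$.*

Thus the vacuum predicted by (1.2) stays forever, and all outgoing walls have Lorentz factors comparable to the incoming one. For the $\phi^6$ model the conclusion is more precise.

**Theorem 1.3.** *Let $U=\phi^2(1-\phi^2)^2$, let $M=1/(2\sqrt2)$ be the kink mass, and let $(\omega_-,\omega_0,\omega_+)$ be $(-1,0,1)$ or $(0,1,0)$. For $\theta$ large and near $\phi_\theta$, there are exactly two walls $k_-<0<k_+$. The successive values of $\Omega$ are $(-1,0,1)$ in the first case and $(0,-1,0)$ in the second, and*
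$$\cosh k_\pm\ge0.914\cosh\theta,\qquad M\le\mu(\{k_\pm\})\le1.046\,M .$$
*If $\psi$ is the solution written in the rest frame of a wall, and $\iota=\pm1$ is the sign of the jump, then*
$$\lim_{y\to0^+}\limsup_{t\to+\infty}\ \frac12\int_{|x|<yt}\psi_t^2+\Big(\psi_x-\iota\sqrt{2U(\psi)}\Big)^2dx\le0.046\,M. \tag{1.5}$$

The integral in (1.5) is the Bogomolny defect, which vanishes for a kink at rest. The second case is the conversion observed by Dorey, Mersh, Romańczukiewicz and Shnir [7]. In particular, their critical velocity is smaller than $1$.

When $n=1$, we say that a wall *carries $j$ kinks* if its jump spans $j$ intervals between consecutive vacua.

**Corollary 1.4.** *Let $N\ge2$, $U=\phi^2\prod_{j=N}^{2N}(\phi-j)^2$ and $(\omega_-,\omega_0,\omega_+)=(N,0,N)$. For $\theta$ large and near $\phi_\theta$, the outgoing walls carry at least $N$ kinks in each direction. The same is true after any small displacement of the double zeros of $U$.*

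**Remark 1.5.** The hypothesis $\sigma<M(\omega_*)$ holds whenever $\Phi_0$ is close to a vacuum (Lemma A.1), but it is a real restriction. A rough numerical integration, used nowhere below, indicates that it fails for the $\phi^4$ model and for the $\phi^6$ collision $(1,0,1)$. In those cases we justify (1.2) only at each fixed value of $\tau$ (Proposition 4.2). We also do not prove that a wall converges to an exact kink, or that the kinks in Corollary 1.4 have distinct velocities.

### 1.2 Organization of the manuscript

In Section 2 we write the energy-momentum tensor in terms of the Hessian of a function $W$, prove that $W/\tau$ almost decreases along timelike rays, and deduce Proposition 1.1. The function $W$ is the analogue of the Airy stress function. For the planar Allen–Cahn equation the corresponding function is convex, and this has been used to identify blow-down limits; see [16, Section 2] and its references. Here $W_{tt}$ has no sign. We combine the usual virial identity with a penalization borrowed from the theory of viscosity solutions, so that $W_{tt}$ only has to be estimated where there is little energy.

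Section 3 shows that a wall can cross only a bounded range of rapidities in a region where $W/\tau$ stays below its mass. Section 4 estimates $W$ after the collision, and Section 5 concludes. Two computations are left to Appendix A.

### 1.3 Notation

We use the coordinates $a=t+x$, $b=t-x$, in which (1.1) reads $4\phi_{ab}=-\nabla U(\phi)$. In the forward cone $a,b>0$ we write $a=\tau e^\eta$, $b=\tau e^{-\eta}$. The values of a function $F(t,x)$ in these two systems are denoted by $F[a,b]$ and $F\langle\tau,\eta\rangle$. We abbreviate $U(\phi)$ to $U$.

By d'Alembert's formula, $\phi_a$ is the sum of an $L^2$ function of $a$ and a continuous function, and similarly for $\phi_b$. The identities below, including those on hyperbolas, therefore extend from smooth solutions to finite energy solutions by approximation.

## 2. Monotonicity methods

### 2.1 The stress potential

For a finite energy solution, define
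$$\alpha(t,x)=\int_x^\infty\Big(|\phi_a|^2+\frac U2\Big)dx',\qquad\beta(t,x)=\int_{-\infty}^x\Big(|\phi_b|^2+\frac U2\Big)dx' .$$
Then $0\le2\alpha\le E-P$ and $0\le2\beta\le E+P$. The conservation laws give $\alpha_a=-|\phi_a|^2$, $\beta_b=-|\phi_b|^2$ and $\alpha_b=\beta_a=U/2$. Hence there is a $C^1$ function $W$, vanishing at the origin, with
$$W_a=\alpha\ge0,\quad W_b=\beta\ge0,\qquad W_{aa}=-|\phi_a|^2,\quad W_{bb}=-|\phi_b|^2,\quad W_{ab}=U/2. \tag{2.1}$$
In particular
$$W_{xx}=-e,\qquad W_{tt}=U-\tfrac12\big(|\phi_t|^2+|\phi_x|^2\big). \tag{2.2}$$
The signs and the second order identities in (2.1) are preserved when $\phi$ and $W$ are composed with a Lorentz boost.

In the forward cone, set
$$w(\tau,\eta)=\frac W\tau,\qquad A=e^\eta\alpha,\qquad B=e^{-\eta}\beta,\qquad\rho=\tau\Big(\frac{|\phi_\tau|^2}2+\frac{|\phi_\eta|^2}{2\tau^2}+U\Big).$$

**Lemma 2.1.** *In the forward cone, $W\ge0$, the quotient $W/\tau^2$ is nonincreasing in $\tau$, and*
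$$0\le A,B\le w,\qquad w_\eta=A-B,\qquad w_{\eta\eta}=A+B-\rho. \tag{2.3}$$
*Moreover*
$$\sqrt{2U}\,|\phi_\eta|\le\rho,\qquad\tau\sqrt{2U}\,|\phi_\tau|\le\rho. \tag{2.4}$$

*Proof.* The function $W$ is nondecreasing and concave in each of $a$ and $b$. So $W\ge0$, $a\alpha\le W$ and $b\beta\le W$. This gives $A,B\le w$ and $\tau W_\tau=a\alpha+b\beta\le2W$. Since $\partial_\eta=a\partial_a-b\partial_b$, we have $w_\eta=A-B$ and
$$A_\eta=A-\tau\big(e^{2\eta}|\phi_a|^2+U/2\big),\qquad B_\eta=-B+\tau\big(e^{-2\eta}|\phi_b|^2+U/2\big).$$
Subtracting, and using $\rho=\tau(e^{2\eta}|\phi_a|^2+e^{-2\eta}|\phi_b|^2+U)$, we get (2.3). Finally, (2.4) is the arithmetic-geometric mean inequality. ∎

### 2.2 Almost monotonicity

We first show that $W$ is nearly concave in time where the energy is small.

**Lemma 2.2.** *There are $m_0,C>0$, depending only on $U$, such that if $L\ge1$ and $\int_{|x-x_0|\le2L}e(t_0,x)\,dx\le m\le m_0$, then*
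$$W(t_0+L,x_0)+W(t_0-L,x_0)-2W(t_0,x_0)\le C\big(mL^{1/2}+m^{3/2}L^{3/2}\big).$$

*Proof.* Take $(t_0,x_0)=(0,0)$. For $|t|\le L$, the energy in $S_t=\{|x|\le2L-|t|\}$ is at most $m$. Thus $U\le m/2$ somewhere in $S_t$, and $\phi(t,S_t)$ has $d$-diameter at most $m$. If $m_0$ is small, this set lies close to a vacuum $\omega$, which by continuity does not depend on $t$. For $u=\phi-\omega$ we obtain
$$\|u\|_{H^1(S_t)}^2+\|u\|_{L^\infty(S_t)}^2\le Cm .$$
By (1.1) and (2.2),
$$W_{tt}=-|u_x|^2-\tfrac14(\partial_t^2-\partial_x^2)|u|^2+U-\tfrac12u\cdot\nabla U\le-\tfrac14(\partial_t^2-\partial_x^2)|u|^2+C|u|^3 .$$

Let $\chi$ be a smooth even probability density supported in $[-1,1]$. Put $\ell=\sqrt L$ and $\chi_\ell=\ell^{-1}\chi(\cdot/\ell)$. Testing the inequality against $(L-|t|)_+\chi_\ell(x)$ gives
$$\int\chi_\ell(x)\big(W(L,x)+W(-L,x)-2W(0,x)\big)dx\le C\Big(\frac m\ell+\frac{mL^2}{\ell^3}+\frac{m^{3/2}L^2}{\ell}\Big).$$
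Since $W_{xx}=-e$ and $\chi$ is even, $|W(t,0)-\int\chi_\ell W(t,\cdot)|\le m\ell$ for $|t|\le L$. The lemma follows. ∎

**Theorem 2.3.** *For each $c>0$ there are $T_0,C>0$, depending only on $U$ and $c$, such that every finite energy solution has the following property. If $\tau\ge T_0$ and $w(\tau,\eta)\le c$, then*
$$w(\tau',\eta)\le w(\tau,\eta)+C\tau^{-1/13}\qquad\text{for all }\tau'\ge\tau. \tag{2.5}$$

*Proof.* It suffices to treat $\tau'\le2\tau$. Indeed, that case, applied with $c+1$ in place of $c$, can be iterated along $2^j\tau$, because the errors are summable. After a boost we may assume $\eta=0$.

Put $w'=w(\tau',0)$, so that $w'\le2c$ by Lemma 2.1. Let
$$\kappa=\tau^{-12/13},\qquad L=\kappa^{-1/3},\qquad\lambda=C_1\kappa^{7/6},$$
with $C_1$ to be chosen. Let $(t_0,x_0)$ be a minimum point of
$$F(t,x)=W(t,x)-w't+\kappa x^2-\lambda t^2$$
on the triangle $|x|\le t\le\tau'$.

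**Step 1.** (The minimum is near the boundary.) Suppose that $t_0-|x_0|\ge4L$ and $t_0\le\tau'-L$. Comparing $F(t_0,x_0)$ with $F(t_0,x_0\pm4L)$, we find
$$\int(4L-|y|)_+\,e(t_0,x_0+y)\,dy\le32\kappa L^2 .$$
So Lemma 2.2 applies with $m=16\kappa L=16\kappa^{2/3}$, provided $T_0$ is large. Comparing $F(t_0,x_0)$ with $F(t_0\pm L,x_0)$, we get
$$2\lambda L^2\le C\big(mL^{1/2}+m^{3/2}L^{3/2}\big)\le C'\kappa^{7/6}L^2 .$$
We fix $C_1=C'$, which makes this impossible.

**Step 2.** (Values near the boundary.) If $t_0-|x_0|<4L$, then $W\ge0$ gives
$$W(t_0,x_0)-w't_0\ge-w'(|x_0|+4L).$$
If $t_0>\tau'-L$, put $s=t_0-|x_0|$. By (2.1) and Lemma 2.1,
$$W(t_0,x_0)\ge W(s,0)\ge\frac{w's^2}{\tau'}\ge w'(2s-\tau')\ge w't_0-2w'(|x_0|+L).$$
In both cases
$$\min F\ge\kappa x_0^2-2w'|x_0|-4w'L-4\lambda\tau^2\ge-\frac{w'^2}\kappa-4w'L-4\lambda\tau^2\ge-C\tau^{12/13}.$$
Since $\min F\le F(\tau,0)\le\tau\,(w(\tau,0)-w')$, this proves (2.5). ∎

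### 2.3 Proof of Proposition 1.1

**Step 1.** (The measure.) We have $0\le w\le2E\cosh\eta$. By Theorem 2.3, $w(\tau,\eta)$ has a limit $w_\infty(\eta)$ as $\tau\to\infty$. By (2.3), the convergence is locally uniform and $w_\infty''\le2w_\infty$. Hence $\mu:=w_\infty-w_\infty''$ is a Radon measure, and $w_\infty$ is differentiable outside its atoms.

The functions $\lambda^{-1}W[\lambda a,\lambda b]$ are concave in each variable and converge to $\tau w_\infty(\eta)$ as $\lambda\to\infty$. Their partial derivatives therefore converge wherever the limit is differentiable. Thus, if $\eta$ is not an atom,
$$\alpha\langle\tau,\eta\rangle\to\alpha_\infty:=\tfrac12e^{-\eta}(w_\infty+w_\infty'),\qquad\beta\langle\tau,\eta\rangle\to\beta_\infty:=\tfrac12e^{\eta}(w_\infty-w_\infty').$$
Integrating the last identity in (2.3), we get $\int_J\rho\,d\eta\to\mu(J)$ for every bounded interval $J$ whose endpoints are not atoms. In particular $\mu\ge0$. Moreover
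$$d\alpha_\infty=-\tfrac12e^{-\eta}\,d\mu,\qquad d\beta_\infty=\tfrac12e^\eta\,d\mu. \tag{2.6}$$
The bounds on $\alpha$ and $\beta$ now give (1.3), and $e=\partial_x(\beta-\alpha)$ gives the limit of the energy. From $0\le A\le w$ and the continuity of $w_\infty$ we also obtain, for every $\eta$,
$$\int_{[\eta,\infty)}e^{\eta-k}\,d\mu(k)\le2w_\infty(\eta). \tag{2.7}$$

**Step 2.** (The step function.) Suppose that $\eta$ is not an atom, and choose an interval $J$ around it with $\mu(\bar J)<\varepsilon$. For large $\tau$, the set $\phi\langle\tau,J\rangle$ has $d$-diameter at most $\varepsilon$ by (2.4), and it contains a point where $U\le\varepsilon/(\tau|J|)$. Since $\varepsilon$ is arbitrary, $\phi\langle\tau,\eta\rangle$ approaches $\mathcal V$. By continuity it converges to a single vacuum $\Omega(\eta)$.

By (2.4) again, $d(\Omega(\eta),\Omega(\eta'))\le\mu([\eta,\eta'])$. So $\Omega$ extends to a function that is locally constant outside the atoms of mass at least $M_0:=\min_\omega M(\omega)$. There are finitely many of these by (1.3).

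**Step 3.** (The values near $\pm\infty$.) For $b'<b$, the difference $\alpha[a,b]-\alpha[a,b']=\int_{b'}^b\beta_a$ is nonnegative, and its integral over $a\in\mathbb R$ is at most $E(b-b')$. Hence $\lim_{a\to\infty}\alpha[a,b]$ does not depend on $b$. It is at most $\alpha[-b,b]=\alpha(0,-b)$, and letting $b\to-\infty$ shows that it is zero.

Therefore $W[a,0]=o(a)$. The bound $a\alpha\le W[a,0]+Eb$ then yields $\alpha_\infty(\eta)\le Ee^{-2\eta}$. For every $s>0$,
$$\sqrt{2U}\,|\phi_x|\le s\big(|\phi_a|^2+U/2\big)+s^{-1}\big(|\phi_b|^2+U/2\big).$$
Integrating over $[x,\infty)$ and optimizing in $s$ gives $d(\phi(t,x),\omega_+)\le2\sqrt{E\alpha(t,x)}$. Hence $\Omega=\omega_+$ for large $\eta$. The other end is symmetric. ∎

## 3. Persistence of a vacuum

By (2.3), a wall creates a corner in $w(\tau,\cdot)$. If $w$ is smaller than the mass of the wall, this corner is a sharp local maximum. Since $w$ almost decreases in $\tau$, the maximum can move only by losing height. The next proposition makes this precise.

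**Proposition 3.1.** *Let $\omega\in\mathcal V$, $M=M(\omega)$ and $0<c<c'<M$. There are $R_1,T_1$, depending only on $U,c,c'$, such that the following holds. Suppose that $T\ge T_1$ and that a finite energy solution satisfies*
$$w(T,\eta)\le c,\qquad d(\phi\langle T,\eta\rangle,\omega)\le M/2\qquad\text{for }\eta\in I:=[\eta_0-R_1,\eta_0+R_1].$$
*Then $d(\phi\langle\tau,\eta_0\rangle,\omega)\le c'$ for all $\tau\ge T$.*

*Proof.* Let $c_1=(c+c')/2$. Choose $0<\delta<1$ and $0<\varepsilon<M/10$ with
$$c_1+4c_1\delta+2\varepsilon\le c',$$
and put $R_1=3+(M+1)/(M-c')$. Below, $o(1)$ denotes quantities that are uniformly small when $T_1$ is large.

By Theorem 2.3 and (2.3), for $\tau\ge T$ and $\eta\in I$,
$$w\le c_1,\qquad|w_\eta|\le c_1,\qquad w_{\eta\eta}\le2c_1-\rho. \tag{3.1}$$
Call a closed interval $J\subset I$ of length $2\delta$ a *window*. For every window,
$$\int_J\rho\,d\eta\le2c_1+4c_1\delta\le2(c'-2\varepsilon)<2(M-2\varepsilon). \tag{3.2}$$

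Let $q=\min(d(\phi,\omega),M)$. By (2.4), $|q_\eta|\le\rho$ and $\tau|q_\tau|\le\rho$. At a given $\tau$, call $\eta$ *low* if $q\le\varepsilon$ and *high* if $q\ge M-\varepsilon$. Call $k$ a *transition* if $[k-\tau^{-1/2},k+\tau^{-1/2}]$ contains both a low and a high point.

Where $\varepsilon<q<M-\varepsilon$, the potential has a positive lower bound. By (3.2), the points of a window that are neither low nor high have measure $O(1/\tau)$. Consequently, a window containing both a low and a high point contains a transition.

Let $\bar q_J(\tau)$ be the mean of $q$ over $J$. We have just shown that
$$\text{if $J$ contains no transition, then }\ \bar q_J\le\varepsilon+o(1)\ \text{ or }\ \bar q_J\ge M-\varepsilon-o(1). \tag{3.3}$$
The first case occurs when $J$ has no high point, the second when it has no low point. Also, by (3.2),
$$\Big|\tau\frac{d}{d\tau}\bar q_J\Big|\le\frac M\delta. \tag{3.4}$$

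**Step 1.** (Transitions are sharp maxima of $w$.) Let $k$ be a transition at time $\tau$, with $[k-\delta,k+\delta]\subset I$. The integral of $\rho$ over $[k-\tau^{-1/2},k+\tau^{-1/2}]$ is at least $M-2\varepsilon$. For $k+\tau^{-1/2}\le\eta\le k+\delta$, integrating (3.1) from $k-\tau^{-1/2}$ gives
$$w_\eta(\tau,\eta)\le c_1+4c_1\delta-(M-2\varepsilon)\le-(M-c').$$
In the same way, $w_\eta\ge M-c'$ on $[k-\delta,k-\tau^{-1/2}]$. Therefore
$$w(\tau,\eta)\le w(\tau,k)-(M-c')|\eta-k|+M\tau^{-1/2}\qquad\text{for }|\eta-k|\le\delta. \tag{3.5}$$

**Step 2.** (Transitions can be followed backward.) Let $k'$ be a transition at time $\tau'$, and suppose that $J=[k'-\delta,k'+\delta]\subset I$. We claim that $J$ contains a transition at each time $\tau\ge T$ with $e^{-\delta/8}\tau'\le\tau\le\tau'$.

By (3.2), $J$ cannot contain three points in the order low, high, low, or in the order high, low, high. Hence at time $\tau'$, up to a set of measure $o(1)$, one half of $J$ is low and the other half is high. So $|\bar q_J(\tau')-M/2|\le\varepsilon+o(1)$. By (3.4),
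$$|\bar q_J(\tau)-M/2|\le M/8+\varepsilon+o(1).$$
This excludes both cases of (3.3), and the claim follows.

**Step 3.** (No transition reaches $\eta_0$.) Suppose that $J_0=[\eta_0-\delta,\eta_0+\delta]$ contains a transition $k_N$ at some time $\tau_N>T$. Choose $N$ so that, with $\tau_j=Te^{j\delta/8}$ for $j<N$, we have $\tau_{N-1}<\tau_N\le e^{\delta/8}\tau_{N-1}$. We construct transitions $k_j$ at the times $\tau_j$, with $|k_j-\eta_0|\le R_1-2$, by descending induction.

Given $k_{j+1}$, Step 2 provides a transition $k_j$ with $|k_j-k_{j+1}|\le\delta$. The window centred at $k_j$ lies in $I$. By (2.5) and (3.5),
$$w(\tau_{j+1},k_{j+1})\le w(\tau_j,k_{j+1})+C\tau_j^{-1/13}\le w(\tau_j,k_j)-(M-c')|k_{j+1}-k_j|+C'\tau_j^{-1/13}.$$
We add the inequalities obtained so far and use $0\le w\le M$. This gives
$$(M-c')\sum_{i=j}^{N-1}|k_{i+1}-k_i|\le M+o(1)\le M+1 .$$
Hence $|k_j-\eta_0|\le R_1-2$, and the induction continues. It ends with a transition $k_0$ at time $T$. This is a contradiction, since $I$ has no high point at that time.

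**Step 4.** (Conclusion.) By Step 3, the alternative (3.3) applies to $J_0$ at all times. Since $\bar q_{J_0}$ is continuous and $\bar q_{J_0}(T)\le M/2$, the first case always holds. So $J_0$ has no high point, and it has low points on both sides of $\eta_0$. By (3.2),
$$2\big(q(\tau,\eta_0)-\varepsilon\big)\le2(c'-2\varepsilon).$$
Thus $q(\tau,\eta_0)\le c'<M$, which is the assertion. ∎

## 4. Estimates in the collision region

In this section we assume only that $\Phi$ is bounded. Put
$$S=\sup|H_1|+\sup|H_2|+|\omega_0|,\qquad D=3S+\sup|\Phi-\Phi_0|+4 .$$
Let $f$ be a smooth map, with global Lipschitz constant $\Lambda$, that equals $\nabla U$ on $\{|z|\le D+1\}$. Fix $\nu>0$ such that $H_1$ and $H_2$ approach their limits at the rate $e^{-\nu|x|}$. Put $\Gamma=\nu\sinh\theta$, and note that
$$\xi_1=\tfrac12(e^{-\theta}a-e^\theta b),\qquad\xi_2=\tfrac12(e^\theta a-e^{-\theta}b).$$

### 4.1 The incoming solution

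**Lemma 4.1.** *For $\theta$ large, the equation $4\tilde\phi_{ab}=-f(\tilde\phi)$ has a solution $\tilde\phi=K+g$ on $\mathbb R^2$ such that*
$$pr\,|g|+r\,|g_a|+p\,|g_b|\le Ce^{pa+rb}\qquad\text{whenever }0<p,r\le\Gamma,\ \ pr\ge\Lambda. \tag{4.1}$$
*The constant $C$ does not depend on $\theta$, $p$ or $r$.*

*Proof.* We solve
$$g[a,b]=-\frac14\int_{-\infty}^a\int_{-\infty}^b\Big(f(K+g)-f(H_1(\xi_1))-f(H_2(\xi_2))\Big)\,db'\,da'. \tag{4.2}$$
Since $f(\omega_0)=0$, for all $\lambda_1,\lambda_2\in[0,\nu]$ we have
$$|f(K)-f(H_1)-f(H_2)|\le C|H_1-\omega_0|\,|H_2-\omega_0|\le Ce^{-\lambda_1\xi_1+\lambda_2\xi_2}.$$
Choose
$$\lambda_1=\frac{e^{-\theta}p+e^\theta r}{\sinh2\theta},\qquad\lambda_2=\frac{e^\theta p+e^{-\theta}r}{\sinh2\theta}.$$
These numbers are at most $\Gamma/\sinh\theta=\nu$, and the exponent becomes $pa+rb$.

In the norm $\sup|g|e^{-pa-rb}$, the right side of (4.2) has Lipschitz constant $\Lambda/(4pr)\le1/4$. The Picard iterates starting from $0$ do not depend on $(p,r)$. So their limit satisfies the bound on $g$ for all admissible pairs at once. Differentiating (4.2) gives the other two bounds. ∎

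Taking $p=r=\Gamma$, we see that $|g|\le1$ for $t\le0$, so $\tilde\phi$ solves (1.1) there. The pairs $(\Gamma,\Gamma/2)$ and $(\Gamma/2,\Gamma)$ bound $g$ and its gradient by $Ce^{\Gamma(3t-|x|)/2}$. We let $\phi_\theta$ be the solution of (1.1) that equals $\tilde\phi$ for $t\le0$. It approaches $K$ exponentially as $t\to-\infty$, and so
$$E\pm P=M_1e^{\pm\theta}+M_2e^{\mp\theta}. \tag{4.3}$$
By finite speed of propagation, $\phi_\theta=\tilde\phi$ in every backward light cone in which $|\tilde\phi|\le D$.

For fixed $a$, the energy of $\phi_\theta$ in $x>a-t$ tends to $0$ as $t\to-\infty$. Hence
$$\alpha[a,b]=\frac12\int_{-\infty}^bU(\phi_\theta[a,b'])\,db', \tag{4.4}$$
and symmetrically for $\beta$. We integrate $\alpha$ along $b=0$ and then $\beta$ along $a=a_0$. For $a_0,b_0>0$ this gives
$$W[a_0,b_0]=\frac12\iint_{Q_+\cup Q_-\cup Q_0}U(\phi_\theta)\,da\,db, \tag{4.5}$$
where
$$Q_+=[0,a_0]\times(-\infty,0],\qquad Q_-=(-\infty,0]\times[0,b_0],\qquad Q_0=[0,a_0]\times[0,b_0].$$

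In the quadrant $a\ge0\ge b$ we have $|K-\omega_+|\le C(e^{-\nu\xi_1}+e^{-\nu\xi_2})$, and the integral of $e^{-2\nu\xi_j}$ over this quadrant is $\nu^{-2}$. The opposite quadrant is similar. Since $U(z)\le C|z-\omega_\pm|^2$ for $|z|\le D$, it follows that
$$\frac12\iint_{Q_+\cup Q_-}U(\phi_\theta)\le C_0+C\iint_{Q_+\cup Q_-}|g|^2\qquad\text{if }|g|\le1\text{ on }Q_+\cup Q_-. \tag{4.6}$$
Here $C_0$ does not depend on $\theta$, $a_0$ or $b_0$.

### 4.2 Justification of the trapping equation

**Proposition 4.2.** *Fix $T>0$. As $\theta-|\eta|\to\infty$,*
$$\phi_\theta\langle T,\eta\rangle\to\Phi(T),\qquad\limsup w(T,\eta)\le\frac1T\Big(C_0+\int_0^T\tau\mathcal E(\tau)\,d\tau\Big).$$

*Proof.* Put $a_0=Te^\eta$ and $b_0=Te^{-\eta}$. Then $e^{-\theta}a_0$ and $e^{-\theta}b_0$ tend to $0$, while $e^\theta a_0$ and $e^\theta b_0$ tend to $\infty$.

**Step 1.** (Outside the forward cone.) By (4.1) with $(p,r)=(1/a_0,\Gamma)$,
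$$|g|\le C\,\frac{a_0}\Gamma\,e^{\Gamma b}\qquad\text{for }a\le a_0,\ b\le0 .$$
A symmetric bound holds for $a\le0$, $b\le b_0$. So $g\to0$ uniformly in these two regions, and also in $L^2(Q_+\cup Q_-)$.

**Step 2.** (Inside the forward cone.) Let $\psi(s,s')=\tilde\phi[a_0s,b_0s']$ on $[0,1]^2$. Then
$$\psi=Z-\frac{T^2}4\int_0^s\!\!\int_0^{s'}f(\psi),\qquad Z=\psi(s,0)+\psi(0,s')-\psi(0,0).$$
For $s,s'>0$, Step 1 shows that $\psi(s,0)$, $\psi(0,s')$ and $\psi(0,0)$ converge respectively to
$$H_1(0)+\omega_+-\omega_0,\qquad\omega_-+H_2(0)-\omega_0,\qquad H_1(0)+H_2(0)-\omega_0 .$$
Thus $Z\to\Phi_0$ pointwise on $(0,1]^2$. Since $|Z|\le3S+3$, the convergence also holds in $L^1$.

The function $\psi_*=\Phi(T\sqrt{ss'})$ solves the same integral equation with $\Phi_0$ in place of $Z$. Iterating the Volterra operator gives
$$\|\psi-\psi_*\|_{L^1}\le C_T\|Z-\Phi_0\|_{L^1}\to0 .$$
The integral equation then shows that $\psi-Z\to\psi_*-\Phi_0$ uniformly. In particular $|\psi|\le D$ eventually, so $\phi_\theta=\tilde\phi$ for $a\le a_0$, $b\le b_0$. Also $\psi(1,1)\to\Phi(T)$, which is the first assertion.

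**Step 3.** (The value of $W$.) Equation (1.2) implies $(\tau^2\mathcal E)'=2\tau U(\Phi)$. Hence the contribution of $Q_0$ to (4.5) converges to
$$\frac{T^2}2\iint_{[0,1]^2}U(\psi_*)=\int_0^T2\tau\,U(\Phi)\ln\frac T\tau\,d\tau=\int_0^T\tau\mathcal E\,d\tau .$$
By (4.6) and Step 1, the remaining contribution is at most $C_0+o(1)$. ∎

### 4.3 Estimate near the outgoing front

**Lemma 4.3.** *Assume that $\Phi_0\in\mathcal V$, and fix $R,T>0$. Then*
$$\limsup_{\theta\to\infty}w(T,\theta-R)\le\tfrac12e^{-R}M_1'+C_0/T .$$

*Proof.* Put $a_0=Te^{\theta-R}$ and $b_0=Te^{R-\theta}$. By concavity in $a$,
$$W[a_0,b_0]\le W[1,b_0]+a_0\,\alpha[1,b_0]. \tag{4.7}$$
By (4.1), $|g|\le C\Gamma^{-1}e^{a+\Gamma b}$, and $\Gamma b_0$ is bounded. So $g\to0$ uniformly and in $L^2$ on $\{a\le1,\ b\le b_0\}$, and $\phi_\theta=\tilde\phi$ there. Since $b_0\to0$, (4.5) and (4.6) give $W[1,b_0]\le C_0+o(1)$.

In (4.4), substitute $b'=-2e^{-\theta}y$. With $y_0=-Te^R/2$, we get
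$$e^\theta\alpha[1,b_0]=\int_{y_0}^\infty U\Big(H_1\big(y+\tfrac12e^{-\theta}\big)+H_2\big(\tfrac12e^\theta+e^{-2\theta}y\big)-\omega_0+g\Big)dy .$$
The difference between the argument of $U$ and $H_1(y)+\omega_+-\omega_0$ tends to $0$ in $L^2(y_0,\infty)$. Since $\sqrt U$ is locally Lipschitz, $\limsup e^\theta\alpha[1,b_0]\le M_1'/2$. Dividing (4.7) by $T$ completes the proof. ∎

## 5. The solution after the collision

### 5.1 Proof of Theorem 1.2

**Step 1.** (Proof of part 1.) Choose $c\in(\sigma,c')$, and take $R_1,T_1$ from Proposition 3.1 with $\omega=\omega_*$. By the definition of $\sigma$, we can fix $T\ge T_1$ with
$$\frac1T\Big(C_0+\int_0^T\tau\mathcal E\,d\tau\Big)<c,\qquad d(\Phi(T),\omega_*)<M(\omega_*)/2 .$$
By Proposition 4.2, there is $R_2$ such that $\phi_\theta$ satisfies
$$w(T,\eta)<c,\qquad d(\phi\langle T,\eta\rangle,\omega_*)<M(\omega_*)/2\qquad\text{for }|\eta|\le\theta-R_2 .$$
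These strict inequalities concern a compact subset of space-time, on which $\phi$ and $W$ depend continuously on the data. They therefore hold near $\phi_\theta$. Proposition 3.1 now gives part 1 for every $R\ge R_1+R_2$.

**Step 2.** (Proof of part 2.) The only vacuum within distance $c'$ of $\omega_*$ is $\omega_*$ itself. So $\Omega=\omega_*$ for $|\eta|<\theta-R$. By (1.3) and (4.3), near $\phi_\theta$ every wall $k$ satisfies
$$M_0e^{|k|}\le E+|P|\le(M_1+M_2+1)e^\theta .$$
After increasing $R$, we have $|k|\le\theta+R$. This proves part 2.

**Step 3.** (Proof of part 3.) The first inequality in (1.4) follows from (1.3) and (4.3). For the second, keep $R$ fixed. By part 2, all the walls $k_j>0$ lie in $[\theta-R,\infty)$. Apply Lemma 4.3 at a large time $T'$, then Theorem 2.3 with $c=M_1'+1$, and then (2.7). For $\theta$ large depending on $T'$, and near $\phi_\theta$, we get
$$\sum_jm_je^{\theta-k_j}\le2e^Rw_\infty(\theta-R)\le M_1'+2e^R\Big(\frac{C_0+1}{T'}+CT'^{-1/13}\Big).$$
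The last term is smaller than $\varepsilon$ if $T'$ is large. The reflection $x\mapsto-x$ gives the mirror statement. ∎

### 5.2 Proof of Theorem 1.3

We have $\Phi_0=0$ in the first case and $\Phi_0=-1$ in the second. Both are vacua different from $\omega_\pm$. By Theorem 1.2, there is at least one wall on each side.

Let $H$ be the kink from $0$ to $1$. In both collisions, the shifted profiles $H_1+\omega_+-\omega_0$ and $H_2+\omega_--\omega_0$ equal $H-1$ up to sign, translation and reflection. By Lemma A.2, on both sides the constant $M_1'$ in (1.4) equals
$$M'=(51-72\ln2)M<1.0935\,M .$$
By (1.4) and the Cauchy–Schwarz inequality, the walls on one side have total mass at most
$$\sqrt{(M+\varepsilon)(M'+\varepsilon)}<1.046\,M$$
for small $\varepsilon$. Each wall has mass at least $M$. Hence there is exactly one on each side, and $\Omega$ takes the stated values.

The second inequality in (1.4) gives $e^{|k_\pm|-\theta}\ge M/(M'+\varepsilon)>0.9144$. This implies $\cosh k_\pm\ge0.914\cosh\theta$ for large $\theta$.

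Finally, let $k$ be a wall and $G(z)=\int_0^z\sqrt{2U}$. Take $y=\tanh\delta$, where $\delta>0$ is small and $k\pm\delta$ are not atoms. In the rest frame of the wall, the energy density is the space derivative of $e^{-k}\beta-e^k\alpha$. By (2.6), the energy of $\psi$ in $|x|<yt$ converges to $\int_{k-\delta}^{k+\delta}\cosh(\eta-k)\,d\mu(\eta)$. The quantity under the limits in (1.5) equals this energy minus
$$\iota\big(G(\psi(t,yt))-G(\psi(t,-yt))\big),$$
and the latter converges to $M$. The quantity is also monotone in $y$. Therefore the left side of (1.5) equals $\mu(\{k\})-M\le0.046\,M$. ∎

### 5.3 Proof of Corollary 1.4

Here $\Phi_0=2N$ is a vacuum. By Theorem 1.2, $\Omega$ equals $2N$ near $\eta=0$ and $N$ near $\pm\infty$. So the walls on each side carry at least $N$ kinks.

If the zeros are slightly displaced, $\Phi_0$ remains close to the largest vacuum $\omega$, and $M(\omega)$ remains bounded below. By Lemma A.1, $\omega_*=\omega$ and $\sigma<M(\omega)$. Theorem 1.2 applies again. ∎

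## Appendix A. Complementary information

**Lemma A.1.** *Let $\omega\in\mathcal V$. If $\delta=|\Phi_0-\omega|$ is small, then $\omega_*=\omega$ and $\sigma\le C\delta^2$. The constants depend only on a lower bound for the Hessian of $U$ at $\omega$ and on a $C^3$ bound for $U$ near $\omega$.*

*Proof.* Since $\mathcal E'=-|\Phi'|^2/\tau\le0$, the function $u=\Phi-\omega$ stays small and $|u|^2\le C\mathcal E\le C\delta^2$. Put
$$Y=\tau\mathcal E+\frac{u\cdot u'}2+\frac{|u|^2}{4\tau}=\tau U(\Phi)+\frac\tau4|u'|^2+\frac\tau4\Big|u'+\frac u\tau\Big|^2\ge\frac{\tau\mathcal E}2 .$$
By (1.2),
$$Y'=U(\Phi)-\tfrac12u\cdot\nabla U(\Phi)-\frac{|u|^2}{4\tau^2}\le C|u|^3\le C\tau^{-3/2}Y^{3/2}.$$
We have $Y(1)\le C\delta^2$, and $\tau^{-3/2}$ is integrable on $[1,\infty)$. Hence $Y\le C'\delta^2$ on $[1,\infty)$ when $\delta$ is small. ∎

**Lemma A.2.** *For the $\phi^6$ kink $H$ from $0$ to $1$, we have $\int2U(H-1)\,dx=(51-72\ln2)M$.*

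*Proof.* We have $H'=\sqrt2H(1-H^2)$ and $U(H-1)=H^2(1-H)^2(2-H)^2$. With $y=1+H$, the integral equals
$$\sqrt2\int_0^1\frac{H(1-H)(2-H)^2}{1+H}\,dH=\sqrt2\int_1^2\Big(-y^3+9y^2-29y+39-\frac{18}y\Big)dy=\sqrt2\Big(\frac{51}4-18\ln2\Big).$$
Since $M=\sqrt2/4$, this is the stated value. Numerically, $51-72\ln2=1.09340\ldots$ ∎
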